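# Unit Hausdorff density for general norms on homogeneous groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Julia and Merlo showed that every homogeneous group carries a norm for which sets with unit Hausdorff density are rectifiable. We prove this for all homogeneous norms that are locally Lipschitz away from the origin and strictly convex on the first layer. We also prove it for all homogeneous norms on step 2 Carnot groups that are Euclidean on the first layer, and for all homogeneous norms on the first Heisenberg group. Along the way we extend Marstrand's density theorem to every norm on $\mathbb R^n$. In the opposite direction, we construct metric spaces with unit density in every real dimension $\alpha\ge15$.

## 1. Introduction

Let $\alpha>0$, and let $\mathscr H^\alpha$ be the Hausdorff measure built from the gauge $(\operatorname{diam}S)^\alpha$. A subset $E$ of a metric space has **unit density** in dimension $\alpha$ if $\mathscr H^\alpha(E)<\infty$ and
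$$\Theta^\alpha(E,x):=\lim_{r\to0}\frac{\mathscr H^\alpha(E\cap B(x,r))}{(2r)^\alpha}=1\qquad\text{for $\mathscr H^\alpha$-a.e. }x\in E .$$
For an integer $m$, the set is **$m$-rectifiable** if countably many Lipschitz images of subsets of $\mathbb R^m$ cover $\mathscr H^m$-almost all of it. Rectifiable sets of finite measure have unit density, by Kirchheim [11]. In Euclidean space the converse follows from work of Besicovitch, Marstrand [15, 16] and Mattila [17].

**Theorem 1.1** (Marstrand, Mattila). *If a subset of Euclidean $\mathbb R^n$ has positive measure and unit density in dimension $\alpha$, then $\alpha$ is an integer and the set is $\alpha$-rectifiable.*

Both conclusions were conjectured to hold in every metric space. Preiss and Tišer [20] proved rectifiability for $\alpha=1$, and Wilson [22] treated strictly convex norms on $\mathbb R^n$. Bate [3] has found purely unrectifiable metric spaces with unit density in the integer dimensions $\alpha\ge2$. The answer therefore depends on the ambient space.

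Julia and Merlo [10] proved the analogue of Theorem 1.1 in any homogeneous group $\mathbb G=V_1\oplus\dots\oplus V_\kappa$, for a suitably chosen smooth-box norm. They point out that their method does not reach the Carnot–Carathéodory distance, even in the Heisenberg group $\mathbb H^1$. Our main result covers large classes of norms at once.

**Theorem 1.2.** *Let $\|\cdot\|$ be a homogeneous norm on $\mathbb G$, and let $|\cdot|$ be its restriction to $V_1$. Assume one of the following:*

- *(a) $\|\cdot\|$ is locally Hölder continuous on $\mathbb G\setminus\{0\}$, in exponential coordinates, with exponent greater than $1/2$;*
- *(b) $\mathbb G$ is a Carnot group of step 2, and $|\cdot|$ is differentiable on $V_1\setminus\{0\}$;*
- *(c) $\mathbb G$ is a Heisenberg group $\mathbb H^n$.*

*Let $E\subset\mathbb G$ satisfy $0<\mathscr H^\alpha(E)<\infty$.*

1. *If $E$ has unit density, then $\alpha$ is an integer and $\mathbb G$ contains an isometric copy of an $\alpha$-dimensional normed space.*
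2. *Suppose also that $|\cdot|$ is strictly convex, or that $\dim V_1\le2$. Then $E$ has unit density if and only if $\alpha$ is an integer and $E$ is $\alpha$-rectifiable.*

Every smooth-box norm satisfies (a) and is Euclidean on $V_1$, so Theorem 1.2 contains the main theorem of [10]. The equivalence also holds for all sub-Riemannian distances on step 2 Carnot groups, and for every homogeneous norm on $\mathbb H^1$.

Part 1 needs no strict convexity because Marstrand's density theorem holds for all norms.

**Theorem 1.3.** *Let $\phi\ne0$ be a Radon measure on a finite-dimensional normed space. If $\lim_{r\to0}r^{-\alpha}\phi(B(x,r))$ exists in $(0,\infty)$ for $\phi$-a.e. $x$, then $\alpha$ is an integer.*

The closest earlier results are those of Del Nin and Merlo [5], for all norms in the plane, and of Lorent [13], for polyhedral norms and $\alpha\le2$.

Bate's examples leave open whether unit density at least forces the dimension to be an integer. It does not.

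**Theorem 1.4.** *For every real $\alpha\ge15$ there is a locally compact abelian group $X$, with an invariant distance, such that $\mathscr H^\alpha(B(x,r))=(2r)^\alpha$ for all $x\in X$ and $0<r\le1$.*

The proof of Theorem 1.2 runs as follows. In a blow-up of $E$, balls solve the isodiametric problem. This forces any two points of the blow-up to lie on a possibly disconnected metric line. Under (a), (b) or (c), such lines project isometrically to $V_1$, and the problem moves to a normed space. There we attach a divergence-free matrix field of trace $\alpha$ to a suitable blow-up, and show that its values are projections.

We do not obtain the equivalence for every homogeneous norm on every group. The remaining cases are listed in Section 7.

Section 2 fixes notation, and Section 3 proves Theorem 1.3. Section 4 relates the isodiametric problem to metric lines. Theorems 1.2 and 1.4 are proved in Sections 5 and 6. Section 7 discusses the Heisenberg groups and the parabolic plane.

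## 2. Preliminaries

We identify $\mathbb G$ with its graded Lie algebra. The product is $*$, and the dilation $\delta_\lambda$ multiplies $V_\ell$ by $\lambda^\ell$. A **homogeneous norm** is a function $\|x\|=d(0,x)$, where $d$ is a left-invariant distance that induces the usual topology and satisfies $d(\delta_\lambda x,\delta_\lambda y)=\lambda d(x,y)$. Its restriction $|\cdot|$ to $V_1$ is a vector space norm, and the projection $\pi_1:\mathbb G\to V_1$ is a 1-Lipschitz morphism [10, Section 2]. Normed spaces are the case $\kappa=1$. Balls are closed.

Passing to a Borel hull, we may assume that $E$ is Borel. We use three facts from [7, 2.10.18–19].

- **(F1)** If $\mathscr H^\alpha(E)<\infty$, then for a.e. $x\in E$,
$$\lim_{\delta\to0}\ \sup\Big\{\frac{\mathscr H^\alpha(E\cap S)}{(\operatorname{diam}S)^\alpha}:\ x\in S,\ 0<\operatorname{diam}S<\delta\Big\}\le1 .$$
- **(F2)** If $\mathscr H^\alpha(E)<\infty$, then $\Theta^\alpha(E,x)=0$ for a.e. $x\notin E$. Hence unit density passes to Borel subsets.
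- **(F3)** If a Radon measure $m$ satisfies $m(B(x,r))=(2r)^\alpha$ for all $x$ and all small $r$, then $\mathscr H^\alpha\le m$.

For a Radon measure $\phi$, put $\phi_{x,r}(A)=r^{-\alpha}\phi(x*\delta_rA)$. The **tangent measures** of $\phi$ at $x$ are the weak limits of $\phi_{x,r_j}$ with $r_j\to0$. If the upper density at $x$ is finite, every sequence $r_j\to0$ has a subsequence along which such a limit exists.

**Definition 2.1.** A nonzero Radon measure $\nu$ is **uniform** if $\nu(B(y,r))=(2r)^\alpha$ for all $y\in\operatorname{spt}\nu$ and $r>0$. It is **extremal** if in addition $\nu(S)\le(\operatorname{diam}S)^\alpha$ for every Borel set $S$.

**Lemma 2.2.** *Let $E\subset\mathbb G$ have unit density, and let $\phi=\mathscr H^\alpha\llcorner E$. Almost all of $E$ is covered by countably many compact sets $K\subset E$ with the following property. For a.e. $x\in K$, every tangent measure $\nu=\lim\phi_{x,r_j}$ is extremal, and its support is the set of cluster points of sequences $\delta_{1/r_j}(x^{-1}*y_j)$ with $y_j\in K$.*

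*Proof.* By Egorov's theorem, choose the sets $K$ so that the density limit and the limit in (F1) are uniform on each of them. By (F2), $\Theta^\alpha(E\setminus K,x)=0$ for a.e. $x\in K$. At such a point, $\operatorname{spt}\nu$ consists of cluster points of the rescaled copies of $K$.

Conversely, let $y$ be a cluster point. Comparing $B(y,r)$ with slightly smaller and slightly larger balls centred at the approximating points gives $\nu(B(y,r))=(2r)^\alpha$.

Finally, a bounded open set $U$ with $\nu(U)>0$ meets the rescaled copies of $K$ for large $j$. Hence $\nu(U)\le\liminf\phi_{x,r_j}(U)\le(\operatorname{diam}U)^\alpha$. Apply this to small neighbourhoods of $S$. ∎

The same argument shows that the tangents of a uniform measure, at points of its support, are uniform and have $0$ in their support. Extremality is inherited as well.

## 3. Uniform measures in normed spaces

In this section $(V,|\cdot|)$ is a finite-dimensional normed space.

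**Proposition 3.1.** *Let $\mathcal U$ be a nonempty family of uniform measures on $V$ that is closed under taking tangents at points of the support. Then $\alpha$ is an integer, and the support of some member of $\mathcal U$ contains an $\alpha$-dimensional subspace.*

The trace computation below goes back to Preiss [19]. The blow-up of a divergence-free matrix field in Step 3 is an idea used by De Philippis, De Rosa and Ghiraldin [6].

*Proof.* Among the $\mu\in\mathcal U$ with $0\in\operatorname{spt}\mu$, choose one whose support spans a subspace of least dimension. Replace $V$ by this subspace. Then the support of every tangent of $\mu$ at a point of $\operatorname{spt}\mu$ spans $V$.

Let $\varphi$ be smooth, nonincreasing and compactly supported on $[0,\infty)$, with $\int\varphi(t)\,d(2t)^\alpha=1$. Let $p(z)\in V^*$ be the subgradient of $|\cdot|$ at $z$ of least length, for a fixed Euclidean structure. The map $p$ is bounded, Borel and odd. Put
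$$\Phi(z)=\varphi(|z|),\qquad G(z)=-\varphi'(|z|)\,p(z).$$
Since $p(z)z=|z|$, radial integration gives
$$\int\Phi\,d\nu=1,\qquad\int G(z)z\,d\nu(z)=\alpha\tag{1}$$
for every uniform $\nu$ with $0\in\operatorname{spt}\nu$.

*Step 1. For $\mu$-a.e. $x$ and every $r>0$,*
$$\int G\,d\mu_{x,r}=0.\tag{2}$$

Let $C_x$ be the union of the supports of the tangents of $\mu$ at $x$. It spans $V$. For a.e. $x$, if $\nu$ is a tangent at $x$ and $v\in\operatorname{spt}\nu$, then $\nu(v+\cdot)$ is also a tangent at $x$ [18, Theorem 14.16]. Its support contains $-v$, so $C_x=-C_x$.

Given $v\in C_x$, there are $t_j\downarrow0$ and $v_j\to v$ with $t_jv_j\in\operatorname{spt}\mu_{x,r}$. By uniformity,
$$\int\frac{\Phi(z-t_jv_j)-\Phi(z)}{t_j}\,d\mu_{x,r}(z)=0 .$$
The integrands are uniformly bounded and supported in a fixed ball. Since $|\cdot|$ is convex and $\varphi'\le0$, they converge pointwise to a limit that is at most $G(z)v$. So the linear form $\int G\,d\mu_{x,r}$ is nonnegative on the symmetric spanning set $C_x$, and it must vanish.

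*Step 2. A divergence-free field.* For $x\in\operatorname{spt}\mu$, define an endomorphism of $V$ by
$$P_r(x)\xi=\int\big(G(z)\xi\big)\,z\,d\mu_{x,r}(z).$$
These maps are uniformly bounded, and $\operatorname{tr}P_r=\alpha$ by (1). Let $\psi\in C^2_c(V)$. By (2) and the oddness of $G$,
$$r^{-\alpha-1}\iint\big(\psi(z)-\psi(x)\big)\,G\Big(\frac{z-x}r\Big)\,d\mu(z)\,d\mu(x)=0 .$$
Where the integrand is nonzero, $x$ lies in a fixed compact set and $\psi(z)-\psi(x)=D\psi(x)(z-x)+O(r^2)$. Therefore $\int D\psi\,P_r\,d\mu=O(r)$.

Choose $r_j\to0$ such that $P_{r_j}$ converges weakly-$*$ in $L^\infty(\mu)$ to some $P$. Then
$$\operatorname{tr}P=\alpha\quad\mu\text{-a.e.},\qquad\int D\psi\,P\,d\mu=0\quad\text{for all }\psi\in C^2_c(V).\tag{3}$$

*Step 3. $P$ is a projection.* Let $x$ be a Lebesgue point of $P$, and let $\nu$ be any tangent of $\mu$ at $x$. Rescaling (3) gives $\int D\psi(z)P(x)\,d\nu(z)=0$. Thus $\nu$ is invariant under translations by $\operatorname{Im}P(x)$.

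Fix $v\ne0$ in $\operatorname{Im}P(x)$. Consider the set of $z$ for which $t\mapsto|z+tv|$ is not differentiable at $0$. It meets each line parallel to $v$ in a countable set, so it is $\nu$-null. At any other point all subgradients agree on $v$. Hence $G(\cdot)v$ is continuous there and equals $-\partial_v\Phi$. Along the radii that define $\nu$, it follows that
$$P_r(x)v\longrightarrow-\int z\,\partial_v\Phi(z)\,d\nu(z)=v\int\Phi\,d\nu=v ,$$
where we integrated by parts on lines parallel to $v$.

The tangent $\nu$ was arbitrary, so $P_r(x)v\to v$ as $r\to0$. Thus $P_{r_j}P\to P$ boundedly and almost everywhere. On the other hand, $P_{r_j}P\to P^2$ weakly-$*$. So $P^2=P$, and
$$\alpha=\operatorname{tr}P(x)=\dim\operatorname{Im}P(x)$$
for a.e. $x$. The support of a tangent at such a point contains $\operatorname{Im}P(x)$. ∎

*Proof of Theorem 1.3.* Choose a compact set $K$ of positive measure on which the density is continuous and its defining limit is uniform. Let $x$ be a $\phi$-density point of $K$. As in Lemma 2.2, a tangent of $\phi$ at $x$ is a positive multiple of a uniform measure. Apply Proposition 3.1 to the family of all uniform measures. ∎

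## 4. The isodiametric problem and metric lines

**Definition 4.1.** A **metric line** is a subset of $\mathbb G$ isometric to a subset of $\mathbb R$ that is unbounded above and below. We order it by such an isometry. A homogeneous norm is **straight** if $\pi_1$ preserves distances on every metric line.

The next lemma is a metric form of the reflection argument of Marstrand and Mattila [15, 17]. Compare also Rigot [21].

**Lemma 4.2.** *Let $Y$ be the support of an extremal measure $\nu$, and let $x,y\in Y$ be distinct. There is $z\in Y$ with $d(y,z)=d(x,y)$ and $d(x,z)=2d(x,y)$. Moreover, $x$ and $y$ lie on a metric line.*

*Proof.* Put $r=d(x,y)$ and suppose that no such $z$ exists. By compactness there is $\varepsilon\in(0,r/2)$ such that $d(x,z)\le2r-3\varepsilon$ for all $z\in Y\cap B(y,r)$. Then
$$S=\big(Y\cap B(y,r-\varepsilon)\big)\cup B(x,\varepsilon/2)$$
has diameter at most $2(r-\varepsilon)$. Its two parts are disjoint, so $\nu(S)=(2(r-\varepsilon))^\alpha+\varepsilon^\alpha$. This contradicts extremality.

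Now let $F\subset Y$ be finite and isometric to a subset of $\mathbb R$, with endpoints $a\ne b$. Apply the first claim to $(a,b)$ to obtain $z$. The triangle inequality gives $d(c,z)=d(c,b)+d(b,z)$ for every $c\in F$, so $F\cup\{z\}$ is again isometric to a subset of $\mathbb R$. Start from $\{x,y\}$ and extend alternately at the two ends. ∎

**Corollary 4.3.** *If the norm is straight, then $\pi_1$ preserves distances on the support of every extremal measure.*

Infinite geodesics in step 2 groups were studied by Hakavuori and Le Donne [9] and by Hakavuori [8], from whom we borrow the idea of shortening a line in a quotient group. Our lines may be discrete, so we also need to dilate their steps.

**Proposition 4.4.** *Under each of the hypotheses (a), (b), (c) of Theorem 1.2, the norm is straight.*

*Proof.* Let $\Lambda$ be a metric line.

*Hypothesis (a).* Let $x<y$ in $\Lambda$. Write $h=x^{-1}*y=h'*\pi_1h$, so that $\pi_1h'=0$. For $z\in\Lambda$ tending to $-\infty$, put $g=z^{-1}*x$ and $R=\|g\|$. Then
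$$R+\|h\|=\|g*h\|\le\|g*h'\|+|\pi_1h| .$$
The coordinates of $\delta_{1/R}h'$ are $O(R^{-2})$, and $\delta_{1/R}g$ lies on the compact unit sphere. If $\theta>1/2$ is the Hölder exponent, then $\|g*h'\|=R+O(R^{1-2\theta})$. Letting $R\to\infty$ gives $\|h\|\le|\pi_1h|$.

*Hypotheses (b) and (c).* Here $x*y=x+y+\frac12[x,y]$. Call $\tau\in V_2$ **free** if, for every $\varepsilon>0$ and $y\in\Lambda$, there are $z,z'\in\Lambda$ with $y\le z\le z'$ and
$$\|z^{-1}*z'*\tau\|\le d(z,z')+\varepsilon .$$
Since $\tau$ is central, every $x\le y$ in $\Lambda$ then satisfies
$$d(x,z')\le\|x^{-1}*y*\tau^{-1}\|+d(y,z')+\varepsilon .$$
Hence $d(x,y)\le\|x^{-1}*y*\tau^{-1}\|$.

Suppose that a one-dimensional subspace $T\subset V_2$ consists of free elements. Then $\Lambda$ projects isometrically into $\mathbb G/T$ with the quotient norm $\inf_{\tau\in T}\|g*\tau\|$. This norm still restricts to $|\cdot|$ on $V_1$. Under (c) the quotient is $V_1$, and we are done. Under (b) we conclude by induction on $\dim V_2$. It remains to find $T$.

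Let $Z$ be the space of central elements of $V_1$, and write $V_1=V'\oplus Z$. Fix a Euclidean norm on $V_2$, also written $|\cdot|$. Take $z_j\in\Lambda$ increasing to $+\infty$, and put
$$k_j=z_j^{-1}*z_{j+1}=(u_j,w_j,t_j)\in V'\times Z\times V_2 .$$
Either the $V'$-components of the $z_j$ are unbounded, or they are bounded and the $V_2$-components are unbounded, or both are bounded. After thinning out $(z_j)$, we are accordingly in one of three cases.

*Case 1: $|u_j|\to\infty$.* The map $u\mapsto[\,\cdot\,,u]$ is injective on $V'$. So there are $e_j\to0$ in $V_1$ with $|[e_j,u_j]|=1$. Along some set of indices, $[e_j,u_j]\to\tau\ne0$. For $s\in\mathbb R$ we have
$$(se_j)*k_j*(-se_j)=k_j*\big(s[e_j,u_j]\big).$$
Hence $\|k_j*(s\tau)\|\le\|k_j\|+o(1)$, and $s\tau$ is free.

*Case 2: $u_j\to0$ and $|t_j|\to\infty$.* Along some infinite set $J$ of indices, $t_j/|t_j|\to\tau$. The elements $g_j=(0,w_j,t_j)$ are central, $k_j=g_j*u_j$, and $\|g_j\|=\|k_j\|+o(1)$. Fix $s>0$.

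For large $j$, choose $\lambda\in(0,1)$ with $(1-\lambda^2)|t_j|=s$. Then
$$g_j*\big(-st_j/|t_j|\big)=\delta_\lambda g_j*\big((1-\lambda)w_j\big).$$
The right side has norm at most $\lambda\|g_j\|+(1-\lambda)|w_j|\le\|g_j\|$. So $-s\tau$ is free.

Next, let $I\subset J$ consist of $\dim Z+\dim V_2+2$ large indices. There is a nontrivial linear relation
$$\sum_{j\in I}s_j\,(w_j,t_j,\|g_j\|)=0 .$$
Scale it so that $\sum s_j^2|t_j|=s$. Then $|s_j|<1$, because $|t_j|>s$. Put $z=z_{\min I}$ and $z'=z_{\max I+1}$. In the product $z^{-1}*z'=k_{\min I}*\dots*k_{\max I}$, replace $k_j$ by $(\delta_{1+s_j}g_j)*u_j$ for each $j\in I$. This multiplies the product by the central element
$$\sum_{j\in I}\big(s_jw_j+2s_jt_j+s_j^2t_j\big)=\sum_{j\in I}s_j^2t_j=s\tau+o(1).$$
Since $\sum s_j\|g_j\|=0$, the norms of the new factors add up to at most $d(z,z')+o(1)$. So $s\tau$ is free as well.

*Case 3: $u_j\to0$, $t_j\to0$ and $|w_j|\to\infty$.* This requires $Z\ne\{0\}$, so it does not occur under (c). Choose $a,b\in V_1$ with $\tau=[a,b]\ne0$. For $w\in Z$ and $s\in\mathbb R$,
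$$w*(s\tau)=\Big(\frac w4+sa\Big)*\Big(\frac w4+b\Big)*\Big(\frac w4-sa\Big)*\Big(\frac w4-b\Big).$$
A differentiable norm on $V_1$ is $C^1$ away from the origin. So the norms of the four factors add up to $|w|+o(1)$ as $|w|\to\infty$. Taking $w=w_j$ shows that $s\tau$ is free.

In each case we can take $T=\mathbb R\tau$. ∎

## 5. Sets with unit density for straight norms

We first move the problem to the first layer.

**Proposition 5.1.** *Let the norm be straight, and let $E\subset\mathbb G$ have unit density. Almost all of $E$ is covered by countably many compact sets $K$ such that $\pi_1|_K$ is bi-Lipschitz and $\pi_1(K)$ has unit density in $(V_1,|\cdot|)$.*

*Proof.* Let $K_0$ be one of the sets from Lemma 2.2. For a.e. $x\in K_0$,
$$\frac{|\pi_1x-\pi_1y|}{d(x,y)}\to1\qquad\text{as }y\to x\text{ in }K_0 .$$
Indeed, if this failed along $y_j\to x$, blowing up at the scales $d(x,y_j)$ would contradict Corollary 4.3.

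By Egorov's theorem and subdivision, almost all of $K_0$ is covered by countably many compact sets $K\subset K_0$ on which this ratio is at least $1/2$ and tends to $1$ uniformly as $d(x,y)\to0$. Then $\pi_1$ preserves the $\mathscr H^\alpha$-measure of subsets of $K$. For $x\in K$ we also have
$$\pi_1\big(K\cap B(x,r)\big)\subset\pi_1(K)\cap B(\pi_1x,r)\subset\pi_1\big(K\cap B(x,(1+o(1))r)\big).$$
Since $K$ has unit density by (F2), so does $\pi_1(K)$. ∎

*Proof of Theorem 1.2.* By Proposition 4.4 the norm is straight. This is the only way in which we use (a), (b) or (c).

*Part 1.* Let $\mathcal U$ consist of the images under $\pi_1$ of the extremal measures on $\mathbb G$. It is nonempty by Lemma 2.2, and its members are uniform by Corollary 4.3.

To see that $\mathcal U$ is closed under taking tangents, let $\nu$ be extremal and $y\in\operatorname{spt}\nu$. Any sequence $\nu_{y,r_j}$ has a subsequence converging to an extremal measure. The projections converge too, because $\pi_1$ preserves the distance to $0$ on all the supports.

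By Proposition 3.1, $\alpha$ is an integer and, for some extremal $\nu$, the set $\pi_1(\operatorname{spt}\nu)$ contains an $\alpha$-dimensional subspace. Its preimage in $\operatorname{spt}\nu$ is the required isometric copy.

*Part 2.* Rectifiable sets have unit density by [11]. For the converse, Proposition 5.1 allows us to assume that $\mathbb G=V_1$.

If $\dim V_1\le2$, then either $\alpha=1$ or $\alpha=\dim V_1=2$. The first case is the theorem of Preiss and Tišer [20], and the second is trivial.

The strictly convex case is the setting of [22], and we include a short proof. At a.e. point of $E$, every tangent $\nu$ is extremal, and its support $Y$ contains $0$. By Lemma 4.2 and strict convexity, $2y-x\in Y$ for all $x,y\in Y$. Hence the closed group $H=\{h:Y+h=Y\}$ satisfies
$$2Y\subset H\subset Y .$$
Let $L$ be its identity component, which is a linear subspace. Then $Y$ coincides with $L$ in a neighbourhood of $L$. Uniformity on small balls gives $\alpha=\dim L$ and $\nu\llcorner L=\mathscr H^\alpha\llcorner L$. This already accounts for the full mass $(2r)^\alpha$ of every ball $B(0,r)$, so $\nu=\mathscr H^\alpha\llcorner L$.

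We conclude with the Marstrand–Mattila criterion [4, Theorem 5.1]. It says that a measure on $\mathbb R^n$ is $\alpha$-rectifiable if, almost everywhere, its lower and upper densities are positive and finite and all its tangents are multiples of Lebesgue measure on $\alpha$-planes. ∎

## 6. The case of general metric groups

Fix $q>1$ and an integer $k\ge1$. Let $\mathbb D=(\mathbb Z/2\mathbb Z)^{\mathbb N}$, with Haar probability measure $\sigma$. For $z\in\mathbb D$ with digits $z_i\in\{0,1\}$, put $[z]=\sum_{i\ge1}q^{-i}z_i$. Equip $M=\mathbb R^k\times\mathbb D$ with the distance
$$d_M\big((x,z),(x',z')\big)=|x-x'|+[z+z'],$$
where $|\cdot|$ now denotes the Euclidean norm. Let $\mu$ be the product of $\sigma$ and of Lebesgue measure normalised on the unit ball. Every ball of radius $r$ has measure
$$v(r)=\int(r-[z])_+^k\,d\sigma(z).$$

For $k=1$ and $q=2$, the space $M$ is an open subset of Bate's example [3]. For general $q$, the ratio of $v(r)$ to the natural power of $r$ oscillates. We remove the oscillation by a further product, and for this we need an isodiametric inequality for pairs of sets. It is in the spirit of the results of Kleitman [12] and Ahlswede–Katona [1] for the Hamming cube.

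For nonempty compact $A,A'\subset M$, let $\rho(A)\ge0$ solve $v(\rho(A))=\mu(A)$. Let $D(A,A')$ be the largest distance between a point of $A$ and a point of $A'$.

**Proposition 6.1.** *We have $\rho(A)+\rho(A')\le D(A,A')$.*

*Proof.* We first prove the analogue in the space $M_N$ with only $N$ digits, where the corresponding objects are written $\mu_N$, $v_N$ and $\rho_N$. For $N=0$ it follows from the Brunn–Minkowski inequality, since $A-A'\subset B(0,D(A,A'))$.

For the inductive step, put $w=q^{-N}$, $D=D(A,A')$ and $f=v_{N-1}$. The function $f$ is convex and nondecreasing on $\mathbb R$, and $2v_N(r)=f(r)+f(r-w)$.

Slice $A$ and $A'$ according to the last digit. Let $a_0,a_1$ and $b_0,b_1$ be the values of $\rho_{N-1}$ on the slices. An empty slice gets the value $-\infty$, and $f(-\infty)=0$. By induction,
$$a_i+b_j+w|i-j|\le D\qquad\text{for }i,j\in\{0,1\}.\tag{4}$$
Put
$$a=\max\Big\{a_0,\,a_1,\,\frac{a_0+a_1+w}2\Big\},$$
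and define $b$ in the same way. Then $f(a_0)+f(a_1)\le f(a)+f(a-w)$. This follows from monotonicity if $|a_0-a_1|\ge w$, and from convexity otherwise. Thus $\rho_N(A)\le a$, and likewise $\rho_N(A')\le b$.

Each of the nine possible values of $a+b$ is at most $D$, either by one inequality in (4) or by the average of two. This completes the induction.

Now project $A,A'\subset M$ onto $A^N,A'^N\subset M_N$. This does not decrease measures and does not increase $D$. Moreover $v_N(r)\le v(r+\varepsilon_N)$, where $\varepsilon_N=\sum_{i>N}q^{-i}$. So $\rho(A)\le\rho_N(A^N)+\varepsilon_N$, and similarly for $A'$. Let $N\to\infty$. ∎

Given $\alpha\ge15$, write $\alpha=\gamma+4+n$ with $\gamma\in[4,5)$ and $n\ge7$ an integer. For the rest of this section we take
$$k=4,\qquad q=2^{1/\gamma},\qquad\ell=\log q,\qquad\beta=\gamma+4 .$$

**Lemma 6.2.** *On $(0,1]$, the function $r^{-\beta}v(r)$ is $\ell$-periodic in $\log r$, and $\log v$ is concave.*

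*Proof.* For $1\le j\le4$, put $U_j(r)=\int(r-[z])_+^j\,d\sigma$. Since $[z]<1/q$ forces $z_1=0$, we have $U_j(r/q)=q^{-\gamma-j}U_j(r)$ for $r\le1$. Write
$$U_j(r)=c_j\,r^{\gamma+j}\,\omega_j(\log r),\qquad c_1=1,\quad c_j=\frac{j\,c_{j-1}}{\gamma+j}.$$
The functions $\omega_j$ are positive, continuous and $\ell$-periodic. For $j\ge2$, the identity $U_j'=jU_{j-1}$ becomes
$$\omega_j'=(\gamma+j)(\omega_{j-1}-\omega_j).\tag{5}$$
Evaluating (5) at the extrema of $\omega_j$ shows that the range of $\omega_j$ lies in that of $\omega_{j-1}$.

Let $a=\min\omega_1$ be attained at $\log r_0$, with $qr_0\le1$. Put $t=(\gamma+1)\ell\le\frac54\log2$. Since $U_1$ is nondecreasing and convex, for $\theta\in[0,1]$ we have
$$U_1(q^\theta r_0)\le U_1\big((1-\theta+\theta q)r_0\big)\le(1-\theta+\theta e^t)\,U_1(r_0).$$
Hoeffding's inequality $(1-\theta+\theta e^t)e^{-\theta t}\le e^{t^2/8}$ now gives $\omega_1\le e^{t^2/8}a<1.1\,a$.

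By (5), $|\omega_2'|\le(\gamma+2)a/10$. So the oscillation of $\omega_2$ is at most $(\gamma+2)\ell a/20<0.06\,a$. Therefore $\omega_2,\omega_3,\omega_4$ take values in a common interval $[b,1.06\,b]$. Since $\beta<9$,
$$\frac{v\,v''}{(v')^2}=\frac{\beta-1}\beta\cdot\frac{\omega_4\,\omega_2}{\omega_3^2}\le\frac89\,(1.06)^2<1 .\qquad∎$$

*Proof of Theorem 1.4.* For $s\in[0,1]$, put $T(s)=\min\{s^{-\beta},q^\beta\}-1$. This function is constant on $[0,1/q]$ and decreasing afterwards. Since $\beta\ge8$ and $q^\beta\le4$, on $(1/q,1)$ we have
$$\frac{T\,T''}{(T')^2}=\Big(1+\frac1\beta\Big)(1-s^\beta)\le\frac98\cdot\frac34<1-\frac1n .$$
So $T^{1/n}$ is concave. Hence
$$\big\{(s,y)\in\mathbb R\times\mathbb R^n:\ |s|\le1,\ |y|^n\le T(|s|)\big\}$$
is the unit ball of a norm $\Psi$. This norm is nondecreasing in $|s|$, and $\Psi(s,y)\ge|s|$.

Let $X=M\times\mathbb R^n$, with the invariant distance $\Psi\big(d_M(p,p'),\,y-y'\big)$. Let $m$ be a constant multiple of $\mu\times\mathscr L^n$.

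*The volume of balls.* For $r\le1$, Fubini's theorem gives
$$m(B(x,r))=Cr^n\int_0^1\big(-T'(s)\big)\,v(rs)\,ds=C'r^{n+\beta}\int_{1/q}^1\omega_4(\log rs)\,\frac{ds}s .$$
The last integral runs over one full period, so it does not depend on $r$. We normalise $m$ so that $m(B(x,r))=(2r)^\alpha$ for $r\le1$.

*The isodiametric inequality.* Let $S\subset X$ be compact with diameter $2r\le2$. Let $S_y\subset M$ be its slice at $y\in\mathbb R^n$, and put $f(y)=\mu(S_y)$. Let $h(y)$ be the measure of the corresponding slice of $B(0,r)$.

Suppose that $S_y$ and $S_{y'}$ are nonempty. Then $\Psi\big(D(S_y,S_{y'}),\,y-y'\big)\le2r$. By Proposition 6.1, the number $s=\frac12\big(\rho(S_y)+\rho(S_{y'})\big)$ satisfies
$$\Psi\Big(s,\frac{y-y'}2\Big)\le r .$$
Taking $y'=y$ shows that $\rho(S_y)\le r\le1$. So Lemma 6.2 applies and gives
$$\sqrt{f(y)f(y')}\le v(s)\le h\Big(\frac{y-y'}2\Big).$$
The Prékopa–Leindler inequality, applied to $f(y)$, $f(-y)$ and $h$, now yields $\int f\le\int h$. In other words, $m(S)\le(\operatorname{diam}S)^\alpha$.

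It follows that $m\le\mathscr H^\alpha$. The reverse inequality is (F3), so $m=\mathscr H^\alpha$. ∎

## 7. Discussion of the Heisenberg groups and the parabolic plane

Julia and Merlo expect that balls are never isodiametric in a homogeneous group other than a vector space. They also look for a distance on $\mathbb H^1$ for which some $C^1_{\mathrm H}$-surface has unit density [10, Sections 4 and 7]. The next corollary confirms the expectation for straight norms, and shows that no homogeneous distance has the second property.

**Corollary 7.1.**

1. *Let the norm on $\mathbb G$ be straight, and let $\mathbb V\not\subset V_1$ be a homogeneous subgroup. Then $B(0,1)\cap\mathbb V$ does not maximise Haar measure among the subsets of $\mathbb V$ of diameter at most 2.*
2. *For any homogeneous norm on $\mathbb H^n$, a set of positive measure and unit density has dimension $\alpha\in\{1,\dots,n\}$.*

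*Proof.* If the ball were a maximiser, a Haar measure of $\mathbb V$ would be extremal. This contradicts Corollary 4.3, because $\pi_1$ is not injective on $\mathbb V$. The second claim follows from Theorem 1.2, since $\mathbb H^n$ is purely $m$-unrectifiable for $m>n$ [2, 14]. ∎

Not every homogeneous norm is straight. Consider the parabolic plane, with dilations $\delta_\lambda(x,t)=(\lambda x,\lambda^2t)$ and norm $|x|+|t|^{1/2}$. The set $\{(s,0):s\le0\}\cup\{(s,1):s\ge0\}$ is a metric line on which $\pi_1$ is not injective. So the exponent $1/2$ in (a) is sharp for Proposition 4.4.

Any argument that covers all homogeneous norms must use more than a discrete group of dilations, because Bate's example embeds in this plane.

**Proposition 7.2.** *The parabolic plane carries an invariant distance $d$, bi-Lipschitz equivalent to the homogeneous ones and with $d(\delta_2p,\delta_2p')=2d(p,p')$, for which some purely 2-unrectifiable set of positive $\mathscr H^2$-measure has unit density.*

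*Proof.* Put
$$\psi(t)=\inf\Big\{\sum_{i\in\mathbb Z}|n_i|2^{-i}:\ n_i\in\mathbb Z,\ t=\sum_{i\in\mathbb Z}n_i4^{-i}\Big\}.$$
This function is even and subadditive, with $\psi(4t)=2\psi(t)$ and $|t|^{1/2}\le\psi(t)\le6|t|^{1/2}$. Let $d$ be the distance given by $|x|+\psi(t)$.

Let $t=\sum\epsilon_i4^{-i}$, where $\epsilon_i\in\{0,\pm1\}$ and $\epsilon_i=0$ for $i\le0$. Let $(n_i)$ be any representation of $t$ of finite cost. The integers $c_i=\sum_{j\le i}(n_j-\epsilon_j)4^{i-j}$ vanish for very negative $i$, and
$$2^{-i}|c_i|\le\sum_{j>i}|n_j-\epsilon_j|2^{-j}\to0\qquad\text{as }i\to\infty .$$
Moreover,
$$|n_i|=|\epsilon_i-4c_{i-1}+c_i|\ge|\epsilon_i|+2|c_{i-1}|-|c_i| .$$
Multiplying by $2^{-i}$ and summing shows that $\psi(t)=\sum|\epsilon_i|2^{-i}$.

Hence $(x,z)\mapsto(x,\sum z_i4^{-i})$ embeds $M$ isometrically, for $k=1$ and $q=2$. In this case $v(r)=r^2/2$ for $r\le1$. By Proposition 6.1 and (F3), $\mathscr H^2=8\mu$ on $M$, so bounded open subsets of $M$ have unit density. Finally, the parabolic plane is a subgroup of $\mathbb H^1$, so it is purely 2-unrectifiable [2]. ∎

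Three questions are not settled here.

- Does unit density imply rectifiability in an arbitrary finite-dimensional normed space $V$, when $2\le\alpha<\dim V$? By Proposition 5.1, a positive answer would remove the extra assumption in part 2 of Theorem 1.2.
- Does Theorem 1.2 hold for homogeneous norms that are not straight?
- Which non-integer $\alpha\in(1,15)$ are dimensions of metric spaces with unit density?
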